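\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title{The optimal rate in the rank-one theorem for BV functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the averaged direction of the derivative of a BV map approaches the rank-one matrices as the derivative concentrates. The answer is a necessary and sufficient Dini condition. The same rate holds for measures satisfying any first-order linear system with constant coefficients.
\end{abstract}

\maketitle

The purpose of this note is to prove the following sharp quantitative form of G.~Alberti's rank-one theorem \cite{Alb}. We fix integers $n,m\ge2$ and a Lipschitz kernel $\rho\ge0$ on $\R^n$ which is radial, nonincreasing in $|x|$, zero outside the unit ball and of integral one. We write $\rho_r:=r^{-n}\rho(\cdot/r)$, and $d(A)$ is the Euclidean distance of $A\in\R^{m\times n}$ from the matrices of rank at most one.

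\begin{theorem}\label{thm:BV}
For an open set $\Omega\subset\R^n$, $u\in BV(\Omega,\R^m)$, $x\in\Omega$ and $k\in\Z$, set
\begin{equation}\label{eq:def}
\delta_k(x):=\sup\left\{d\left(\frac{\rho_r*Du(x)}{\rho_r*|Du|(x)}\right):\
\begin{aligned}&0<r<\dist(x,\partial\Omega),\\ &2^k\le\rho_r*|Du|(x)<2^{k+1}\end{aligned}\right\},
\end{equation}
with $\sup\emptyset:=0$. Let $\omega:[0,1]\to[0,\infty)$ be nondecreasing and let $S(\omega):=\sum_{i\ge0}\omega(2^{-i})$.
\begin{itemize}
\item[(a)] If $S(\omega)<\infty$, then for all $\Omega$ and $u$
\[
\int_\Omega\sum_{k\in\Z}\delta_k\,\omega(\delta_k)\,d|Du|\le C\,S(\omega)\,|Du|(\Omega),
\]
where $C$ depends only on $n$ and $\rho$.
\item[(b)] If $S(\omega)=\infty$, there is $u\in BV((0,1)^n,\R^m)$ such that $\sum_{k\ge0}\delta_k\,\omega(\delta_k)=\infty$ on a set of positive $|D_su|$-measure.
\end{itemize}
\end{theorem}

Here $D_su$ is the part of $Du$ which is singular with respect to Lebesgue measure; our reference for $BV$ functions is \cite{AFP}. The functions $\delta_k$ are Borel, since the sets $\{\delta_k>t\}$ are $\sigma$-compact. The kernel $\rho$ is a superposition of characteristic functions of centered balls. Hence, by the Besicovitch differentiation theorem, at $|D_su|$-a.e.\ $x$ the density $\rho_r*|Du|(x)$ tends to infinity as $r\to0$ and the quotient in \eqref{eq:def} tends to $\frac{D_su}{|D_su|}(x)$. The rank-one theorem is therefore equivalent to the statement that $\delta_k(x)\to0$ as $k\to+\infty$, for $|D_su|$-a.e.\ $x$.

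The condition $S(\omega)<\infty$ is the Dini condition $\int_0^1\omega(s)\frac{ds}s<\infty$. In particular,
\[
\sum_k\delta_k(x)^p<\infty\qquad\text{for $|Du|$-a.e.\ $x$ and every }p>1,
\]
and this is false for $p=1$. The scales are counted by the growth of the density, because the density may stay almost constant over arbitrarily long ranges of radii. At $\mathcal H^{n-1}$-a.e.\ jump point the density is comparable to $1/r$ for small $r$, so there the sum runs over all small dyadic radii.

The rank-one property was conjectured in \cite{ADG} and established in \cite{Alb}. A.~Massaccesi and D.~Vittone \cite{MV} found a short geometric proof, and G.~De Philippis and F.~Rindler \cite{DR} extended the result to measures satisfying a linear PDE. It also holds in Carnot groups \cite{DMV,DGMV} and in RCD spaces \cite{ABP}. These statements concern the limit and give no rate. Quantitative estimates for fields close to a fixed direction, subspace or convex cone appear in \cite{AA,ADHRS,BW,DP}, and \cite{AA} records Rindler's question of how the distance from the wave cone controls singularity.

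The closest work is the solution of the vanishing mass conjecture by L.~Gennaioli and F.~Rindler \cite{GR}. Their heat flow method, as developed in \cite[Section 3]{DGPR}, bounds the Fisher information of the density weighted by the \emph{square} of $d$, which is an analogue of the case $p=2$. Theorem \ref{thm:BV} requires an estimate that is linear in $d$, up to an unavoidable logarithm.

We prove this estimate for every first-order operator $\mathcal A=\sum_{j=1}^nA_j\partial_j$, where the $A_j$ are linear maps between finite-dimensional Euclidean spaces $V$ and $W$. For $v\in V$ define $T(v):\R^n\to W$ by $T(v)\xi:=\sum_j\xi_jA_jv$, normalize $\mathcal A$ so that $|T(v)\xi|\le|v||\xi|$, and put
\begin{equation}\label{eq:d}
d(v):=\min_{|\xi|=1}|T(v)\xi|.
\end{equation}
The zero set of $d$ is the wave cone of $\mathcal A$. For the row-wise curl on $V=\R^{m\times n}$ one has $|T(A)\xi|^2=|A|^2|\xi|^2-|A\xi|^2$, so the two definitions of $d$ agree.

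\begin{theorem}\label{thm:A}
Let $\nu$ be a finite $V$-valued measure on an open set $\Omega\subset\R^n$ such that $\tau:=\mathcal A\nu$ is a finite measure, and let $r_0>0$. Define $\delta_k$ by \eqref{eq:def} and \eqref{eq:d}, with $\nu$ in place of $Du$ and with radii $r\le r_0$. Then, for $0<\eps\le\frac12$,
\begin{equation}\label{eq:log}
\sum_{k\in\Z}\int_{\{\delta_k>\eps\}}\delta_k\,d|\nu|\le C\log\frac1\eps\,\big(|\nu|(\Omega)+r_0|\tau|(\Omega)\big),
\end{equation}
where $C$ depends only on $n$ and $\rho$.
\end{theorem}

We shall see that the order $\log\frac1\eps$ is optimal for gradients. The passage from \eqref{eq:log} to the Dini estimate works for every $\mathcal A$, so the first-order case of \cite{DR} holds with the rate of Theorem \ref{thm:BV}(a). We do not treat discontinuous kernels or operators of higher order.

The proof rests on a lemma which produces test maps. Let $\mathcal K$ be the convex hull of the singular $n\times n$ matrices of operator norm at most one; it is a compact set. We denote by $|E|$ the Lebesgue measure of $E$, and by $\nabla F$ the matrix whose columns are the gradients of the components of $F$. From now on, $c$ and $C$ are positive constants depending only on $n$ and $\rho$.

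\begin{lemma}
Let $0<\kappa\le\frac12$ and let $\mathcal P$ be a finite family of cubes in $\R^n$ with $\sum_{P\in\mathcal P}|P|\le\kappa^{3n}$. Then there are a smooth map $F:\R^n\to\R^n$ and matrices $G_P\in\mathcal K$ such that
\[
|F-\mathrm{id}|\le C\kappa\ \text{ and }\ |\nabla F|\le C\ \text{ on }\R^n,\qquad|\nabla F-G_P|\le C\kappa\ \text{ on each }P\in\mathcal P.
\]
\end{lemma}

The Lemma combines optimal transport, used for divergence-free tensors by D.~Serre \cite{Ser}, with the convex envelope argument familiar from the Alexandrov--Bakelman--Pucci estimate. We also borrow the selection procedure of \cite{CF}, the use of Hellinger sums from \cite{Kak}, and the device of charging errors to the growth of the $L^1$ norm of a martingale, which appears in the martingale rank-one theorem of \cite{ASW}. We first deduce the two theorems, and prove the Lemma at the end.

\begin{proof}[Proof of Theorem \ref{thm:A}]
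Let $\sigma_1(X)\ge\dots\ge\sigma_n(X)\ge0$ be the singular values of a linear map $X:\R^n\to W$. The sums $\|X\|_k:=\sigma_1(X)+\dots+\sigma_k(X)$ are the Ky Fan norms, see \cite[Chapter IV]{Bha}. If $G$ is singular and has operator norm at most one, then $\sigma_i(XG)\le\sigma_i(X)$ and $\sigma_n(XG)=0$. By convexity,
\begin{equation}\label{eq:KF}
\|XG\|_n\le\|X\|_{n-1}\qquad\text{for all }G\in\mathcal K.
\end{equation}
The seminorms $p(v):=\|T(v)\|_{n-1}$ and $q(v):=\|T(v)\|_n$ satisfy
\[
d=q-p,\qquad p(v)\le q(v)\le n|v|.
\]
We extend $\nu$ and $\tau$ by zero outside $\Omega$ and write $\mu:=|\nu|$. For a cube $Q$ we put
\[
\theta(Q):=\mu(Q)/|Q|,\qquad H(Q):=\sqrt{\mu(Q)|Q|}.
\]

\smallskip
\emph{Step 1: reduction to cubes.} For each $a\in\{0,\frac13\}^n$, the cubes $2^{-j}([0,1)^n+b+(-1)^ja)$, with $j\in\Z$ and $b\in\Z^n$, form a dyadic grid. Every open ball $B(x,r)$ lies in a cube of side at most $12r$ from one of these $2^n$ grids. It is thus enough to consider one grid. We say that a pair $(x,r)$, with $x\in\Omega$, $r<\dist(x,\partial\Omega)$ and $r\le r_0$, is \emph{attached} to a dyadic cube $Q$ if
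\[
B(x,r)\subset Q,\qquad\side Q\le12r,\qquad d(\rho_r*\nu(x))>\eps\,\rho_r*\mu(x).
\]
Define $\delta_{k,Q}$ like $\delta_k$, using only pairs attached to $Q$, and let $D(Q)$ be the supremum of $r^nd(\rho_r*\nu(x))$ over these pairs. By monotone convergence, it suffices to bound
\[
I:=\sum_k\int\max_{Q\in\mathcal F}\delta_{k,Q}\,d\mu
\]
by the right-hand side of \eqref{eq:log} for every finite family $\mathcal F$ of cubes with $D(Q)>0$.

A dyadic subcube of $Q$ has \emph{depth} $t$ if its side is $2^{-t}\side Q$. Fix $c_1\in(0,\frac12)$ with $\rho\ge c_1$ on $B(0,c_1)$, and an integer $N$ with $12\sqrt n\,2^{-N}<c_1$. If $(x,r)$ is attached to $Q$ and $Q'$ is the subcube of depth $N$ containing $x$, then
\begin{equation}\label{eq:dens}
c_1\mu(Q')\le r^n\rho_r*\mu(x)\le C\mu(Q).
\end{equation}
On $Q'$ we therefore have $\delta_{k,Q}\le CD(Q)/(2^k|Q|)$, and $\delta_{k,Q}=0$ unless $2^k|Q|\ge c\mu(Q')$. Summing a geometric series for each $Q'$ with $\mu(Q')>0$, we get
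\begin{equation}\label{eq:one}
\sum_k\int\delta_{k,Q}\,d\mu\le CD(Q).
\end{equation}

\smallskip
\emph{Step 2: selection.} We find $\cS\subset\mathcal F$ such that
\begin{equation}\label{eq:sel}
I\le C\sum_{Q\in\cS}D(Q),\qquad\sum_{Q\in\cS,\ Q\subset R}H(Q)\le CH(R)\quad\text{for every dyadic cube }R.
\end{equation}
Call $Q\in\mathcal F$ \emph{regular} if $\theta(Q')\ge\theta(Q)/2$ for all its subcubes $Q'$ of depth $N$. We put all irregular cubes in $\cS$; their contribution to $I$ is controlled by \eqref{eq:one}. For every dyadic cube, $\Delta(Q):=H(Q)-\sum_{Q'}H(Q')$ is nonnegative by the Cauchy--Schwarz inequality, and telescoping gives $\sum_{Q\subset R}\Delta(Q)\le NH(R)$. The identity
\[
2\sqrt{\theta(Q)}\,\Delta(Q)=\sum_{Q'}|Q'|\big(\sqrt{\theta(Q')}-\sqrt{\theta(Q)}\big)^2
\]
shows that $\Delta(Q)\ge cH(Q)$ when $Q$ is irregular. So the irregular cubes obey the second bound in \eqref{eq:sel}.

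For $l\in\Z$, let $\mathcal F^l$ consist of the regular cubes with $2^l\le\theta(Q)<2^{l+1}$, and put $\alpha(Q):=D(Q)/\mu(Q)$. By \eqref{eq:dens}, for $Q\in\mathcal F^l$ we have $\delta_{k,Q}\le C\alpha(Q)\chi_Q$, and $\delta_{k,Q}=0$ unless $|k-l|\le C$. Examine the cubes of $\mathcal F^l$ in order of decreasing $\alpha$, and select $Q$ if the cubes of $\mathcal F^l$ already selected cover at most half of its $\mu$-measure. We add the resulting family $\cS^l$ to $\cS$.

Every $Q\in\mathcal F^l$ with $\alpha(Q)>t$ has at least half of its mass in the union of the cubes of $\cS^l$ with $\alpha>t$. Applying this to the maximal such $Q$ and integrating in $t$ gives
\[
\int\max_{Q\in\mathcal F^l}\alpha(Q)\chi_Q\,d\mu\le2\sum_{Q\in\cS^l}D(Q).
\]
This completes the proof of the first bound in \eqref{eq:sel}. Next, the parts of the cubes of $\cS^l$ not covered by earlier ones are disjoint, and each carries at least half of the mass of its cube. A union of cubes of $\mathcal F^l$ inside $R$ has mass at most $\min\{\mu(R),2^{l+1}|R|\}$, as one sees from its maximal cubes. Since $H(Q)\le2^{-l/2}\mu(Q)$ on $\mathcal F^l$,
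\[
\sum_l\ \sum_{Q\in\cS^l,\ Q\subset R}H(Q)\le2\sum_l2^{-l/2}\min\{\mu(R),2^{l+1}|R|\}\le CH(R),
\]
and \eqref{eq:sel} is proved.

The second bound improves to exponential decay. Let $\Sigma_h(R)$ be the sum of $H(P)$ over those $P\in\cS$, $P\subset R$, which are strictly contained in at least $h$ cubes of $\cS$ lying in $R$. Applying \eqref{eq:sel} inside each cube for which this number is exactly $h$, we get $\Sigma_h(R)\le C(\Sigma_h(R)-\Sigma_{h+1}(R))$. Hence
\begin{equation}\label{eq:decay}
\Sigma_h(R)\le C2^{-ch}H(R).
\end{equation}

\smallskip
\emph{Step 3: the estimate on one cube.} Let $\cS_i$ consist of the cubes of $\cS$ which are strictly contained in exactly $i$ cubes of $\cS$. They are disjoint, and their union $U_i$ decreases with $i$. For $Q\in\cS_i$ and $h\ge1$ define
\[
E_h(Q):=\sum_{P\in\cS_{i+h},\ P\subset Q}p(\nu(P))-p(\nu(Q))+\Lambda\,\mu(Q\setminus U_{i+h}).
\]
Here $\Lambda=\Lambda(n,\rho)\ge n$ is a large constant, so that $E_h(Q)\ge0$. We claim that there is a positive integer $J\le C\log\frac1\eps$ such that
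\begin{equation}\label{eq:local}
D(Q)\le C\sum_{j\ge1}2^{-j}E_{jJ}(Q)+C\,|\tau|(Q)\side Q\qquad\text{for all }Q\in\cS.
\end{equation}

Let $(x,r)$ be attached to $Q\in\cS_i$. The claim is invariant under translations and dilations, so we assume that $x=0$ and $r=1$. Put $\varphi:=\rho/\mathrm{Lip}(\rho)$, which takes values in $[0,1]$, and $z:=\int\varphi\,d\nu$. We have to estimate $d(z)$. For $j\ge1$ set
\[
\psi_j:=\min\{(\varphi-2^{-j})^+,2^{-j}\},\quad z_j:=\int\psi_j\,d\nu,\quad B_j:=\{\varphi>2^{-j-1}\},\quad\kappa_j:=c_0\eps4^{-j},
\]
where $c_0\in(0,1)$ is chosen at the end of this step. The functions $\psi_j$ are $1$-Lipschitz, their sum is $\varphi$, and $\spt\psi_j\subset B_j\subset Q\cap\Omega$. As the pair is attached,
\begin{equation}\label{eq:mass}
\mu(B_j)\le2^{j+1}\int\varphi\,d\mu\le2^{j+1}d(z)/\eps.
\end{equation}

Fix $j$. Consider the subcubes $R$ of $Q$ of depth $j+N$ which meet $\spt\psi_j$; they are contained in $B_j$. The cubes of $\cS_{i+jJ}$ inside $Q$ have depth at least $jJ$. If $J>N$, each of them that meets $\spt\psi_j$ therefore lies in one of the cubes $R$. Every cube of $\cS_{i+jJ}$ inside $R$ is counted in $\Sigma_{jJ-j-N}(R)$. By \eqref{eq:decay} we can thus choose $J\le C\log\frac1{c_0\eps}$, independently of $j$ and $Q$, so that
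\[
\sum_{P\in\cS_{i+jJ},\ P\subset R}H(P)\le12^{-n}\kappa_j^{3n}H(R).
\]
Call such a cube $P$ \emph{heavy} if $\theta(P)>\theta(R)$, and \emph{light} otherwise. Since $H=|\cdot|\sqrt\theta$ and $\mu=H\sqrt\theta$, the heavy cubes in $R$ have total volume at most $12^{-n}\kappa_j^{3n}|R|$, and the light ones have total mass at most $\kappa_j\mu(R)$. Let $\mathcal P$ be the family of the heavy cubes from all the $R$, and let $U$ be its union. Then
\begin{equation}\label{eq:split}
|U|\le\kappa_j^{3n},\qquad\int_{\R^n\setminus U}\psi_j\,d\mu\le2^{-j}\mu(Q\setminus U_{i+jJ})+\kappa_j\mu(B_j).
\end{equation}

Take $F$ and $G_P$ from the Lemma with $\kappa=\kappa_j$, and abbreviate $\mathcal E_j:=\kappa_j(\mu(B_j)+|\tau|(Q))$. For $f\in C_c^1(\Omega)$ the equation reads $\int T(d\nu)\nabla f=-\int f\,d\tau$. We apply it to the components of $\psi_j\,(\mathrm{id}-F)$, first mollifying $\psi_j$ and then passing to the limit. This gives
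\[
\Big\|T(z_j)-\int\psi_j\,T(d\nu)\nabla F\Big\|_n\le C\mathcal E_j.
\]
On a cube $P\in\mathcal P$ with center $x_P$ we have $|\psi_j-\psi_j(x_P)|+|\nabla F-G_P|\le C\kappa_j$. Moreover, $\|T(\nu(P))G_P\|_n\le p(\nu(P))$ by \eqref{eq:KF}. Therefore
\begin{equation}\label{eq:key}
q(z_j)\le\sum_{P\in\mathcal P}\psi_j(x_P)\,p(\nu(P))+C\int_{\R^n\setminus U}\psi_j\,d\mu+C\mathcal E_j.
\end{equation}

Choose a linear functional $L\le p$ on $V$, independent of $j$, with $L(\nu(Q))=p(\nu(Q))$. The number $L(z_j)$ equals $\sum_{P\in\mathcal P}\psi_j(x_P)L(\nu(P))$ up to errors of the same form as in \eqref{eq:key}. We subtract, and use $p-L\ge0$, $\psi_j\le2^{-j}$ and \eqref{eq:split}:
\begin{align*}
q(z_j)-L(z_j)&\le2^{-j}\Big(\sum_{P\in\cS_{i+jJ},\ P\subset Q}(p-L)(\nu(P))+C\mu(Q\setminus U_{i+jJ})\Big)+C\mathcal E_j\\
&\le2^{-j}E_{jJ}(Q)+C\mathcal E_j.
\end{align*}
The last inequality holds for large $\Lambda$, because $\sum_PL(\nu(P))\ge p(\nu(Q))-n\mu(Q\setminus U_{i+jJ})$. Now sum over $j$. By the subadditivity of $q$ and \eqref{eq:mass},
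\[
d(z)\le q(z)-L(z)\le\sum_{j\ge1}2^{-j}E_{jJ}(Q)+Cc_0\,d(z)+C|\tau|(Q),
\]
with $C$ independent of $c_0$. Choosing $c_0$ with $Cc_0\le\frac12$ proves \eqref{eq:local}.

\smallskip
\emph{Step 4: summation.} The numbers $e_i:=\sum_{P\in\cS_i}p(\nu(P))+\Lambda\mu(\R^n\setminus U_i)$ lie in $[0,\Lambda\mu(\Omega)]$, and
\[
\sum_{Q\in\cS}E_h(Q)=\sum_{i\ge0}(e_{i+h}-e_i)\le h\Lambda\,\mu(\Omega).
\]
All cubes of $\cS$ have side at most $12r_0$, so $\sum_{Q\in\cS}|\tau|(Q)\side Q\le24r_0|\tau|(\Omega)$. From \eqref{eq:sel} and \eqref{eq:local} we conclude that $I\le CJ\mu(\Omega)+Cr_0|\tau|(\Omega)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BV}]
(a) Apply Theorem \ref{thm:A} to the curl and $\nu=Du$. Here $\tau=0$, so we may let $r_0\to\infty$. The numbers $a_i:=\omega(2^{1-i})-\omega(2^{-i})$, $i\ge1$, are nonnegative. Since $\omega(0+)=0$, they satisfy
\[
\sum_{i\ge1}i\,a_i=S(\omega),\qquad\omega(t)\le\sum_{i\ge1}a_i\,\chi_{\{t>2^{-i}\}}\quad\text{for }0<t\le1.
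\]
It remains to multiply \eqref{eq:log}, with $\eps=2^{-i}$, by $a_i$ and to sum.

\smallskip
(b) Let $(\eta_k)_{k\ge0}$ be negative integer powers of $2$, all below a small constant depending on $n$ and $\rho$, with $\sum_k\eta_k\le1$. Put $s_0:=1$ and $s_{k+1}:=\eta_k^2s_k$. Start from $K_0:=[0,1]$. To obtain $K_{k+1}$, divide each of the intervals of length $s_k$ forming $K_k$ into closed intervals of length $s_{k+1}$, and keep the first, the third, and so on. Let $\gamma$ be the probability measure giving mass $2^ks_k$ to each interval of $K_k$, for every $k$. It is singular, because $|K_k|=2^{-k}$.

Let $g$ be the $1$-periodic function equal to $0$ on $[0,\frac12)$ and to $1$ on $[\frac12,1)$. On $\Omega:=(0,1)^n$ define $u:=(u_1,u_2,0,\dots,0)$ by
\[
u_1(x):=\gamma([0,x_1]),\qquad u_2:=\sum_{k\ge0}w_k,\qquad w_k(x):=\eta_k2^ks_k\,\chi_{K_k}(x_1)\,g(x_2/s_k).
\]
Then $\lambda:=|Du_1|=\gamma\otimes\mathcal L^{n-1}$ is a probability measure on $\Omega$. By a \emph{$k$-cell} we mean a closed cube of the grid $s_k\Z^n$ contained in $K_k\times[0,1]^{n-1}$. For $j\ge k$, the measures $\lambda$ and $|Dw_j|$ are carried by the $k$-cells, and every $k$-cell $Z$ satisfies
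\begin{equation}\label{eq:cells}
\lambda(Z)=2^ks_k^n,\qquad|Dw_j|(Z)\le C\eta_j\lambda(Z).
\end{equation}
Hence $u\in BV(\Omega,\R^m)$, $|Du|(\Omega)\le C$ and $\lambda\le|D_su|$.

For $\lambda$-a.e.\ $x$ there is a unique $k$-cell containing $x$; let $y^k(x)$ be its center. Under $\lambda$ the random vectors $\xi^k:=(y^{k+1}-y^k)/s_k$ are independent. Each is uniformly distributed on a grid in $[-\frac12,\frac12]^n$, of mesh $2\eta_k^2$ in the first direction and $\eta_k^2$ in the others. With $c_1$ as in Step 1 above, put
\[
t_k:=\max\{\eta_k,\,4|\xi^k_2|/c_1\},\qquad Y_k:=\{|\xi^k|_\infty\le\tfrac14,\ t_k\le\tfrac18\}.
\]

Let $x\in Y_k$ and $r:=t_ks_k$. The closure of $B(x,r)$ lies in the interior of the $k$-cell of $x$. In that interior, the functions $w_j$ with $j<k$ are constant, while $w_k$ jumps by $\eta_k2^ks_k$ across a single hyperplane, at distance at most $c_1r/2$ from $x$. There $u$ also agrees with the map $y\mapsto(2^ky_1,w_k(y),0,\dots,0)$, up to an additive constant and an error of at most $C2^ks_{k+1}$. Putting the derivative on the kernel to estimate the error, we obtain
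\[
\big|\rho_r*Du(x)-2^k(\mathbf e_1\otimes\mathbf e_1+\beta\,\mathbf e_2\otimes\mathbf e_2)\big|\le C2^k\frac{\eta_k^2}{t_k},\qquad\text{where }\ c\,\frac{\eta_k}{t_k}\le\beta\le C\frac{\eta_k}{t_k}.
\]
Since $\eta_k$ is small and $\eta_k\le t_k$, it follows that
\[
d(\rho_r*Du(x))\ge c2^k\eta_k/t_k,\qquad\rho_r*|Du|(x)\ge c2^k.
\]
We also have $\rho_r*|Du|(x)\le C2^k$. Indeed, $w_k$ contributes $2^k\beta$, and the contributions of $u_1$ and of the $w_j$ with $j>k$ are bounded by applying \eqref{eq:cells} to the at most $C(r/s_{k+1})^n$ $(k+1)$-cells which meet the ball. Consequently, for an integer $i_0=i_0(n,\rho)\ge3$,
\begin{equation}\label{eq:X}
X_k:=2^{-i_0}\frac{\eta_k}{t_k}\,\chi_{Y_k}\le\max_{|l-k|\le C}\delta_l\qquad\lambda\text{-a.e.}
\end{equation}

For each power of two $t\in[2\eta_k,\frac18]$, the set $Y_k\cap\{t/2<t_k\le t\}$ has $\lambda$-measure at least $ct$. Writing $S_\eta:=\sum_{\eta\le2^{-i}\le1}\omega(2^{-i})$, we deduce that
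\begin{equation}\label{eq:mean}
\int X_k\,\omega(X_k)\,d\lambda\ge c\,\eta_k\sum_t\omega(2^{-i_0}\eta_k/t)\ge c\,\eta_k\big(S_{\eta_k}-(i_0+1)\,\omega(1)\big).
\end{equation}
Suppose that $S(\omega)=\infty$. For each $j\ge1$ pick a sufficiently small power of two $\eta\le2^{-j}$ with $S_\eta\ge2^j$, and repeat it $2^{-j}/\eta$ times. The resulting sequence has $\sum_k\eta_k=1$ and $\sum_k\eta_kS_{\eta_k}=\infty$. The variables $X_k\,\omega(X_k)$ are independent, nonnegative and uniformly bounded, and by \eqref{eq:mean} their expectations have infinite sum. By Kolmogorov's three series theorem and the zero-one law, $\sum_kX_k\,\omega(X_k)=\infty$ $\lambda$-a.e. In view of \eqref{eq:X}, this proves (b).
\end{proof}

The same construction shows that the logarithm in \eqref{eq:log} is optimal. For a small power of two $\eps$, take $\omega:=\chi_{(\eps,1]}$ and a sequence with $\eta_k=\eps$ for $k<1/(2\eps)$. By \eqref{eq:X} and \eqref{eq:mean}, the left-hand side of \eqref{eq:log}, with $\nu=Du$ and $r_0=1$, is at least $c\log\frac1\eps$, whereas $|Du|(\Omega)\le C$.

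\begin{proof}[Proof of the Lemma]
If $\mathcal P$ is empty, take $F=\mathrm{id}$. Otherwise let $x_P$ be the center of $P$, put
\[
O:=\bigcup_{P\in\mathcal P}B(x_P,\kappa^{-2}\diam P),
\]
and define $s$ by $|B(0,s)|=2|O|$. Then $|O|\le C\kappa^n$, so $s\le C\kappa$.

By Brenier's theorem \cite[Theorem 2.12]{Vil}, there is a convex function $\phi$ whose gradient maps the uniform probability measure on $O$ to the one on $B(0,s)$. Replacing $\phi$ by the supremum of its supporting affine functions of slope at most $s$, we may assume that it is $s$-Lipschitz on $\R^n$. By McCann's Jacobian equation \cite[Theorem 4.8]{Vil}, its Alexandrov Hessian satisfies $\det D^2\phi=2$ a.e.\ in $O$.

Let $\Gamma$ be the convex envelope of $f(x):=\frac12|x|^2-\phi(x)$. Expanding the square, we see that $\frac12|x|^2-\Gamma(x)$ is the supremum of
\[
\sum_i\lambda_i\big(\phi(x+y_i)-\tfrac12|y_i|^2\big)
\]
over all finite convex combinations with $\sum_i\lambda_iy_i=0$. It is therefore convex and $s$-Lipschitz. It follows that $\Gamma$ is of class $C^{1,1}$, with
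\[
0\le D^2\Gamma\le\mathrm{Id},\qquad|\nabla\Gamma-\mathrm{id}|\le s.
\]

We claim that $D^2\Gamma$ is singular a.e.\ in $O$. Suppose that $\Gamma$ and $\phi$ are twice differentiable at $x$, with $\det D^2\phi(x)=2$ and $D^2\Gamma(x)>0$. Let $\ell$ be the affine function tangent to $\Gamma$ at $x$. Then $\Gamma-\ell\ge0$ vanishes only at $x$. The continuous coercive function $f-\ell\ge\Gamma-\ell$ has the same infimum as its convex envelope $\Gamma-\ell$, and attains it. Thus $f(x)=\Gamma(x)$. This forces $D^2f(x)\ge0$, so $0\le D^2\phi(x)\le\mathrm{Id}$, contradicting $\det D^2\phi(x)=2$. Hence $D^2\Gamma\in\mathcal K$ a.e.\ in $O$.

We now smooth $\nabla\Gamma$ at the variable scale $t(x):=\kappa\dist(x,\R^n\setminus O)$, by setting
\[
F_0(x):=\int\nabla\Gamma(x-t(x)y)\,\rho(y)\,dy,\qquad G_P:=\rho_{t(x_P)}*D^2\Gamma(x_P).
\]
We have $G_P\in\mathcal K$ because $B(x_P,t(x_P))\subset O$. The function $t$ is $\kappa$-Lipschitz and at most $s$. Therefore $F_0$ is $2$-Lipschitz, $|F_0-\mathrm{id}|\le2s$, and
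\[
|\nabla F_0(x)-\rho_{t(x)}*D^2\Gamma(x)|\le C\kappa\qquad\text{for a.e.\ }x\in O.
\]
By the definition of $O$ we have $\diam P\le\kappa\,t(x_P)$. For $x\in B(x_P,\diam P)$, both $|x-x_P|$ and $|t(x)-t(x_P)|$ are then at most $\kappa\,t(x_P)$. So the kernels $\rho_{t(x)}(x-\cdot)$ and $\rho_{t(x_P)}(x_P-\cdot)$ differ by at most $C\kappa$ in $L^1$. It follows that $|\nabla F_0-G_P|\le C\kappa$ a.e.\ in this ball, which is a neighborhood of $\overline P$. Since $\mathcal P$ is finite, a smooth mollification $F$ of $F_0$ at a sufficiently small scale has all the required properties.
\end{proof}

\end{document}
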